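\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\bh}{\mathbf h}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\ms}{\mathsf s}
\newcommand{\mg}{\mathsf g}
\newcommand{\mr}{\mathsf r}
\newcommand{\mq}{\mathsf q}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
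\numberwithin{equation}{section}

\title{Bulk universality for generalized Wigner matrices\\ under the Lindeberg condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ real symmetric or complex Hermitian matrix with independent centered entries, whose variances are at most $C/N$ and form a doubly stochastic matrix with a spectral gap. We prove that the local eigenvalue statistics of $X$ converge to the sine process, in measure with respect to the bulk energy, if and only if the entries satisfy Lindeberg's condition. Thus bulk universality holds exactly when the semicircle law does. If, in addition, a fixed fraction of each variance comes from fluctuations of size $o((\log N)^{-1/2})$, then the convergence holds at every bulk energy and extends to all correlation functions. This covers i.i.d.\ entries with only a finite variance, and the scale $(\log N)^{-1/2}$ is sharp. For the Erd\H os--R\'enyi graph we obtain universality in measure whenever $Np\to\infty$, and at every bulk energy whenever $Np/\log N\to\infty$.
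\end{abstract}

\section{Introduction}

The spectrum of a large random matrix with independent entries is universal on two scales. Globally, the density of eigenvalues follows the semicircle law. On the scale of the eigenvalue spacing, the Wigner--Dyson--Mehta conjecture \cite{M} predicts the statistics of the Gaussian orthogonal or unitary ensemble (GOE or GUE). The right hypothesis for the global statement has long been known to be Lindeberg's condition; see Pastur \cite{P}, and Chin \cite{C} for converse results. In this paper we ask whether the local statement requires anything more.

Johansson \cite{J} proved bulk universality for Hermitian Wigner matrices with a Gaussian component of order one. This component was removed in \cite{EPRSY,TV,ESY}. Erd\H os, Yau and Yin \cite{EYY} then treated generalized Wigner matrices, whose variances are comparable but not equal. They proved universality of the energy-averaged correlation functions for entries with subexponential decay, subject to an inequality between the third and fourth moments. That inequality was removed in \cite{EYY2} and the averaging in \cite{BEYY,LSY}, while the decay was reduced to $4+\e$ moments in \cite{EKYY}. The weakest moment assumption we know of is that of Aggarwal \cite{A}. He proved fixed energy universality for real generalized Wigner matrices with $2+\e$ bounded moments, and raised the case of i.i.d.\ entries with only a finite variance. That case was known for Hermitian matrices with a Gaussian component of order one \cite{J2}.

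Lindeberg's condition also admits very sparse matrices, such as the centered adjacency matrix of the Erd\H os--R\'enyi graph $G(N,p)$ with $Np\to\infty$. For this graph, bulk universality was proved for $Np\ge N^\e$ by Huang, Landon and Yau \cite{HLY}, and recently for $(\log N)^{2+\e}\le Np\le N^{1-\e}$ by Henheik and Knowles \cite{HK}. The latter work uses the theorem of Bourgade and Huang \cite{BH} that the sine process is characterized by its loop equations. Random regular graphs of fixed degree were settled in \cite{HHW,O}. Unlike a regular graph, $G(N,p)$ with $Np\ll\log N$ has many vertices of atypical degree. They create localized eigenvectors (see \cite{ADK}), and the local semicircle law is false in its usual uniform form.

We show that Lindeberg's condition is necessary and sufficient for bulk universality of generalized Wigner matrices, with convergence in measure in the energy. Under this condition alone the convergence can fail at every single energy. We give a sharp additional condition under which it holds at all bulk energies, and this condition includes the finite variance case.

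The main new step is a local semicircle law that tolerates exceptional vertices. The usual self-consistent equation for the Green's function $G$ is of no use, since a few large $G_{jj}$ may dominate its sums. We use only an inequality for its imaginary part, from which the large terms can be dropped. It shows that the geometric mean of the $|G_{jj}|$ is essentially at most one, as long as most $G_{jj}$ are near their semicircle value. On the other hand, $\log G_{jj}$ evaluated along a planar Brownian motion is a conformal martingale, and in the bulk its real part starts near zero. So the inequality is saturated. This determines $|G_{jj}|$, and conformality then determines $\arg G_{jj}$. Playing a harmonic logarithmic average against a convexity inequality is an idea of Aizenman, Sims and Warzel \cite{ASW} for Schr\"odinger operators on trees; see also \cite{B}. The Perron--Frobenius bound in the argument is that of Ajanki, Erd\H os and Kr\"uger \cite{AEK}. A stopping time lets us combine these in a finite matrix down to the scale $1/N$.

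We identify the limit by the theorem of \cite{BH}. The route from quantum unique ergodicity to the loop equations is also taken by Guionnet, Huang and Wang \cite{GHW}. As in He, Huang and Wang \cite{HHW}, we derive these equations in a microscopic limit in which the relevant eigenvector components are Gaussian. Other borrowed tools are credited where they are used.

Our results give no rate of convergence and do not address gaps with a fixed label. The upper bound $C/N$ on the variances is used throughout, so narrow band matrices are not covered.

\section{Main results}

Let $S=(s_{ij})$ be a symmetric $N\times N$ matrix with nonnegative entries. We assume that, with constants $C_0$ and $\delta>0$ independent of $N$,
\begin{gather}
\sum_j s_{ij}=1,\qquad s_{ij}\le C_0/N, \label{S1}\\
\text{$1$ is a simple eigenvalue of $S$, and all others lie in $[-1+\delta,1-\delta]$.}\label{S2}
\end{gather}
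Condition \eqref{S2} is automatic if $Ns_{ij}\ge\delta$, which is the case treated in \cite[Theorem 2.2]{EYY}. Here some variances may vanish.

A \emph{generalized Wigner matrix} is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $X$ whose entries $x_{ij}$, $i\le j$, are independent, with $\E x_{ij}=0$ and $\E|x_{ij}|^2=s_{ij}$. For $\beta=2$ we also require $\E x_{ij}^2=0$ when $i\ne j$. The laws of the entries may depend on $i,j$ and $N$. \emph{Lindeberg's condition} is
\begin{equation}\label{L}
\lim_{N\to\infty}\frac1N\sum_{i,j}\E|x_{ij}|^2\one(|x_{ij}|>\e)=0\qquad\text{for every }\e>0.
\end{equation}
A random matrix $H$ of the same symmetry class is a \emph{small perturbation} of $X$ if the pairs $(x_{ij},h_{ij})$, $i\le j$, are independent, and there is a deterministic matrix $Y$ of that class with
\begin{equation}\label{pert}
\sum_{i,j}\P(h_{ij}\ne x_{ij}+y_{ij})=o(N),\qquad \tr Y^2=o(N).
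\end{equation}
The basic case is $H=X$.

Let $G(z)=(H-z)^{-1}$ and $\av A=N^{-1}\tr A$. Let $\varrho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$, and let $m(z)$ be its Stieltjes transform, so that $m=-1/(z+m)$. For $|E|\le2$ the boundary value satisfies $|m(E)|=1$ and $\im m(E)=\pi\varrho(E)$.

\begin{theorem}[Local semicircle law]\label{thm:lsc}
Let $X$ satisfy \eqref{L} and let $H$ be a small perturbation of $X$. Suppose that $\eta_N\to0$ and $N\eta_N\to\infty$. Then, with $G=G(E+\ii\eta_N)$,
\begin{gather}
\frac1N\sum_j\int_\R\E\,\big|\im G_{jj}-\pi\varrho(E)\big|\rd E\to0,\label{lsc1}\\
\int_{-2}^2\E\Big[\frac1N\sum_j|G_{jj}-m(E)|\wedge1+|\av G-m(E)|\wedge 1\Big]\rd E\to0.\label{lsc2}
\end{gather}
\end{theorem}

Denote the eigenvalues of $H$ by $\lambda_\alpha$. For $|E|<2$ define the point process
\[
\Xi_E=\sum_\alpha\delta_{N\varrho(E)(\lambda_\alpha-E)}.
\]
Point configurations carry the vague topology. We write $\Sine$ for the bulk limit of the GOE or GUE, normalized to have intensity one.

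\begin{theorem}[Universality under the Lindeberg condition]\label{thm:main}
For a generalized Wigner matrix $H=X$ the following are equivalent.
\begin{enumerate}
\item[(a)] Lindeberg's condition \eqref{L} holds.
\item[(b)] The expected empirical eigenvalue distribution converges weakly to $\varrho$.
\item[(c)] For every bounded continuous function $F$ of a point configuration,
\[
\lim_{N\to\infty}\int_{-2}^2\big|\E F(\Xi_E)-\E F(\Sine)\big|\rd E=0.
\]
\end{enumerate}
If (a) holds, then (c) holds for every small perturbation of $X$ as well.
\end{theorem}

For the fixed energy result, let $\tilde x_{ij}$ be the difference of two independent copies of $x_{ij}$. We assume that, for a constant $c_0>0$ and a sequence $q=q_N$,
\begin{equation}\label{F}
\E|\tilde x_{ij}|^2\one(|\tilde x_{ij}|\le1/q)\ge c_0s_{ij}\qquad(i\ne j).
\end{equation}

\begin{theorem}[Universality at a fixed energy]\label{thm:fixed}
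Let $H=X$ satisfy \eqref{L}, and \eqref{F} with $q^2/\log N\to\infty$. If $E_N\to E\in(-2,2)$, then $\Xi_{E_N}$ converges in law to $\Sine$. The correlation functions converge too: for every $k$ and every compactly supported continuous $O:\R^k\to\R$, the expectation of the sum of $O$ over $k$-tuples of points of $\Xi_{E_N}$ with distinct labels converges to the same quantity for $\Sine$.
\end{theorem}

\noindent\emph{Example 1. Finite variance.} If the variables $|x_{ij}|^2/s_{ij}$ are uniformly integrable, then \eqref{L} holds, and so does \eqref{F} with $q=N^{1/4}$. In particular, Theorem \ref{thm:fixed} applies to Wigner matrices whose entries have a fixed centered law with finite variance. A different finite variance on the diagonal is absorbed by a rescaling by $1+O(1/N)$.

\medskip
\noindent\emph{Example 2. Infinite variance.} Let $\xi_{ij}$, $i\le j$, be real, centered and i.i.d., in the domain of attraction of the normal law with norming constants $a_N$. Put $b_N^2=N\operatorname{Var}(\xi\one(|\xi|\le a_N))\sim a_N^2$. Truncating $\xi_{ij}$ at $a_N$, centering and dividing by $b_N$ gives a matrix satisfying \eqref{L}, of which $H=(\xi_{ij}/b_N)$ is a small perturbation. So (c) holds for $H$.

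\begin{corollary}[Erd\H os--R\'enyi graphs]\label{cor:ER}
Let $H$ be the adjacency matrix of $G(N,p)$, $p\le1/2$, divided by $\sqrt{(N-1)p(1-p)}$. If $Np\to\infty$, then (c) of Theorem \ref{thm:main} holds. If $Np/\log N\to\infty$, then the conclusions of Theorem \ref{thm:fixed} hold.
\end{corollary}

For $Np\le(1-\e)\log N$, isolated vertices destroy universality at $E=0$. The next statement shows that convergence in measure in Theorem \ref{thm:main} cannot be replaced by convergence almost everywhere, and that the growth condition on $q$ in Theorem \ref{thm:fixed} cannot be weakened.

\begin{proposition}\label{prop:sharp}
For every $C_1\ge1$ there is a real symmetric matrix $X$ with i.i.d.\ entries, satisfying \eqref{L} and \eqref{F} with $q^2=C_1\log N$, such that $\Xi_E$ is not tight for any $E\in(-2,2)$.
\end{proposition}

The proofs have three steps. \emph{Step 1} is the local semicircle law, proved for most energies in Section \ref{sec:lsc} and for a fixed energy in Section \ref{sec:fix}. \emph{Step 2} is quantum unique ergodicity for the eigenvectors in a microscopic window (Section \ref{sec:que}). It makes the variance profile invisible. \emph{Step 3} replaces a single row of $H$ by a Gaussian row and deduces the loop equations (Section \ref{sec:univ}). Section \ref{sec:rest} proves the remaining statements, and the Appendix contains three probabilistic estimates.

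\medskip
\emph{Convention.} Throughout, $I$ is a compact subinterval of $(-2,2)$, $z=E+\ii\eta$ and $K=N\eta$. Constants $c,C$ may depend on $I$ and on the ensemble, but not on $N$ or $K$. For vectors, products are taken entrywise, $\av v=N^{-1}\sum_jv_j$, $\|v\|_r=\av{|v|^r}^{1/r}$, and $|v|$ is otherwise the Euclidean norm. The index $\iota$ is uniform on $\{1,\dots,N\}$ and independent of everything else. We set
\[
\omega_k=\sum_j\E|x_{kj}|^2(|x_{kj}|\wedge1),\qquad \omega_k'=\sum_j\P(h_{kj}\ne x_{kj}+y_{kj}).
\]
Then \eqref{L} is equivalent to $\av\omega\to0$, and \eqref{pert} gives $\av{\omega'}\to0$.

\section{Proof of the local semicircle law}\label{sec:lsc}

\subsection{Preliminaries}

Let $H^{(k)}$ be the minor with row and column $k$ removed, and $G^{(k)}$ its resolvent, extended by zero. Let $\E_k$ denote conditional expectation given $H^{(k)}$. Let $\bh_k,\bx_k,\by_k$ be the $k$-th columns of $H,X,Y$ with the diagonal entry set to zero. We use the standard identities
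\begin{equation}\label{schur}
-\frac1{G_{kk}}=z-h_{kk}+\bh_k^*G^{(k)}\bh_k,\qquad G-G^{(k)}=\frac{Ge_ke_k^*G}{G_{kk}},\qquad \eta GG^*=\im G.
\end{equation}
By the last two, $G-G^{(k)}$ has trace norm at most $1/\eta$. In particular
\begin{equation}\label{minor}
\frac1N\sum_j|G_{jj}-G^{(k)}_{jj}|\le\frac1K.
\end{equation}
The same bounds hold for the change of $G$ under a Hermitian perturbation of rank one.

A Herglotz function $u$, that is, a holomorphic self-map of the upper half plane, satisfies $|u'(w)|\le\im u(w)/\im w$. Hence, for $\eta\le\eta'$ and for $w,w'$ in a fixed compact set,
\begin{equation}\label{herg}
\Big|\frac{u(E+\ii\eta)}{u(E+\ii\eta')}-1\Big|\le\frac{\eta'}\eta-1,\qquad |u(w)-u(w')|\le C\im u(w').
\end{equation}

Next, $\|Sv\|_\infty\le C_0\|v\|_1$ and $(1-\zeta S)^{-1}=1+\zeta S(1-\zeta S)^{-1}$. Together with \eqref{S2}, this gives
\begin{equation}\label{stab}
\|(1-\zeta S)^{-1}v\|_r\le C\|v\|_r\qquad(r=1,\infty)
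\end{equation}
whenever $|\zeta|\le1$ and $\av v=0$. If $\zeta=m(z)^2$ with $E\in I$, then $|1-\zeta|\ge c$, and \eqref{stab} holds for all $v$.

Finally, put $\Delta_k=G_{kk}-m(z)$, $(SG)_k=\sum_js_{kj}G_{jj}$ and $d_k=1+G_{kk}(z+(SG)_k)$. Then
\begin{equation}\label{defect}
d_k=G_{kk}\big(h_{kk}-\bh_k^*G^{(k)}\bh_k+(SG)_k\big),\qquad \Delta_k=mG_{kk}(S\Delta)_k-md_k.
\end{equation}

\begin{lemma}\label{lem:global}
In the setting of Theorem \ref{thm:lsc}, $G_{\iota\iota}(z)\to m(z)$ in probability, locally uniformly in $z$.
\end{lemma}

\begin{proof}
Fix $z$ with $\eta\ge2$. For $H=X$, Lemma \ref{lem:quad}(a) and \eqref{minor} give $\E\|d\|_1\to0$, while \eqref{defect} gives $\|\Delta\|_1\le\frac14\|\Delta\|_1+\|d\|_1$. In general $H-X=Y+Z$ with $\E\operatorname{rank}Z=o(N)$. So the resolvents of $H$ and $X$ differ by $o(N)$ in expected trace norm. Vitali's theorem extends the convergence to all $z$.
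\end{proof}

The following inequality replaces the self-consistent equation. It needs no a priori bound on $G$. Fix $L\ge1$, let $\phi(y)=\min\{y,(2L-y)_+\}$, and define
\[
t_k=\sum_js_{kj}\,\phi(\im G_{jj}),\qquad f_k=\frac{(t_k|G_{kk}|^2-\im G_{kk})_+}{1+|G_{kk}|^2}.
\]

\begin{lemma}\label{lem:onesided}
There is a sequence $\e_N'\to0$ such that, for every $z$ with $K\ge1$,
\[
\P\big(\av f>\e_N'+CK^{-1/2}\big)\le e^{-c\sqrt K}.
\]
\end{lemma}

\begin{proof}
By \eqref{schur}, $\im G_{kk}\ge|G_{kk}|^2\,\bh_k^*(\im G^{(k)})\bh_k$. Hence $f_k\le(t_k-\bh_k^*(\im G^{(k)})\bh_k)_+$. Replacing $G$ by $G^{(k)}$ in $t_k$ costs at most $C_0/K$. Since $\phi(y)\le y\one(y\le2L)$, Lemma \ref{lem:quad}(b) gives
\[
\E_kf_k\le C(\sqrt{\omega_k}+\omega_k'+K^{-1/2}).
\]
Moreover $\av f$ is a Lipschitz function of the vector $(G_{jj})$ in the norm $\|\cdot\|_1$. By \eqref{minor}, it is within $C/K$ of a function of $H^{(k)}$. Now apply Lemma \ref{lem:conc} with $t=K^{-1/2}$.
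\end{proof}

\subsection{Proof of Theorem \ref{thm:lsc}}

Let $a=\min_I\im m\in(0,1]$ and $L=24/a$. Let $E_0$ be uniform on $I$ and independent of $H$. By Lemma \ref{lem:global} we can choose $\eta_0>\eta_N$ tending to zero so slowly that, with $z_0=E_0+\ii\eta_0$,
\begin{equation}\label{start}
G_{\iota\iota}(z_0)-m(E_0)\to0\quad\text{in probability.}
\end{equation}

\emph{Step 1. A random path.} Let $B$ be a planar Brownian motion started at $z_0$, independent of $H$. Let $\sigma$ be the first time at which $\im B=\eta_N$. Put $T_0=0$, and let $T_{n+1}$ be the first exit time after $T_n$ from the disc with center $B_{T_n}$ and radius $\frac12\im B_{T_n}$. Let $n_*$ be the first $n$ with $T_n\ge\sigma$, and set $z_n=B_{T_n\wedge\sigma}$ for $n\le n_*$.

Averaging over a circle gives $\E[1/\im B_{T_{n+1}}\,|\,B_{T_n}]=\frac2{\sqrt3}\big/\im B_{T_n}$. Since $\im B_{T_n}\ge\eta_N/2$ for $n\le n_*$, optional stopping yields
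\[
\E\sum_{n\le n_*}\frac1{N\im z_n}\le\frac C{N\eta_N}\to0.
\]
The path is independent of $H$, so we may apply Lemma \ref{lem:onesided} at each $z_n$ and take a union bound. Thus there is a deterministic $\e=\e_N\to0$ such that, with probability $1-o(1)$,
\begin{equation}\label{path}
\av{f(z_n)}\le\e^2\qquad\text{for all }n\le n_*.
\end{equation}

\emph{Step 2. The martingale.} Call $z$ \emph{good} if $|G_{jj}(z)-m(E_0)|\le a/2$ for all but at most $N/(2C_0)$ indices $j$. Let $\tau$ be the first $n\le n_*$ for which $z_n$ is not good, and $\tau=n_*$ if there is none. By \eqref{start}, $\P(\tau=0)\to0$. Put
\[
g_j=G_{jj}(z_\tau),\qquad u_j=\log g_j-\log G_{jj}(z_0),\qquad \ell_j=\re u_j.
\]
Given $H$ and $E_0$, the process $\log G_{jj}(B_t)$, stopped at $T_\tau\wedge\sigma$, is a conformal local martingale with imaginary part in $(0,\pi)$. Its real and imaginary parts have the same quadratic variation. By the Burkholder--Davis--Gundy inequality,
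\begin{equation}\label{mart}
\E\ell_j=0,\qquad \E|u_j|^2=2\,\E\ell_j^2,\qquad \E\ell_j^4\le C.
\end{equation}

\emph{Step 3. The Perron--Frobenius bound.} Suppose that $\tau\ge1$ and \eqref{path} holds, and evaluate $t_k$ and $f_k$ at $z_\tau$. The point $z_{\tau-1}$ is good. By Harnack's inequality, $\im g_j\in[a/6,9/2]$ for all but $N/(2C_0)$ indices. Hence $t_k\ge a/12$ for \emph{every} $k$, by \eqref{S1}.

The set $J=\{k:f_k\le\e\}$ has at least $(1-\e)N$ elements. For $k\in J$,
\[
(t_k-\e)|g_k|^2\le\im g_k+\e,
\]
and in particular $|g_k|\le L$ when $N$ is large. Let $v_k=\phi(\im g_k)+\e>0$, so that $(Sv)_k=t_k+\e$. For $k\in J$ we obtain $|g_k|^2(Sv)_k\le(1+C\e)v_k$. Since $2|g_jg_k|\le|g_j|^2v_k/v_j+|g_k|^2v_j/v_k$, it follows that
\begin{equation}\label{PF}
\frac1N\sum_{j,k\in J}s_{jk}|g_j||g_k|\le\frac1N\sum_{k\in J}|g_k|^2\frac{(Sv)_k}{v_k}\le1+C\e.
\end{equation}

\emph{Step 4. Saturation.} Let $r_k=\min\{e^{\ell_k},2L\}$. By \eqref{start} and $|m(E_0)|=1$, we have $r_\iota-|g_\iota|\to0$ in probability, and $\log r_\iota=\ell_\iota$ with probability $1-o(1)$. As $r$ is bounded, \eqref{PF} gives $\E\av{r\,(Sr)}\le1+o(1)$. As $|\log r_k|\le|\ell_k|$, \eqref{mart} gives $\E\av{\log r}\to0$. Therefore
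\[
\E\,\frac1N\sum_{j,k}s_{jk}\big(r_jr_k-1-\log(r_jr_k)\big)\le o(1).
\]
The function $x-1-\log x$ is nonnegative and vanishes only at $x=1$. So $\ell_j+\ell_k\to0$ in probability when the pair $(j,k)$ is drawn with probability $s_{jk}/N$. By \eqref{mart} this convergence holds in $L^2$. Using \eqref{S2},
\[
2\delta\,\E\av{\ell^2}\le2\,\E\av{\ell\,(\ell+S\ell)}=\E\,\frac1N\sum_{j,k}s_{jk}(\ell_j+\ell_k)^2\to0.
\]
By \eqref{mart} again, $\E|u_\iota|^2\to0$. Hence $g_\iota-m(E_0)\to0$ in probability.

It follows that $z_\tau$ is good with probability $1-o(1)$, and on this event $z_\tau=B_\sigma$. The variable $\re B_\sigma$ is independent of $(H,\iota)$, and it is the sum of $E_0$ and an independent Cauchy variable of width $\eta_0-\eta_N\to0$. Its law therefore approaches the uniform law on $I$ in total variation. Since $I$ is arbitrary, the first term in \eqref{lsc2} tends to zero.

Both $\im G_{jj}$ and $\pi\varrho$ have integral $\pi$ over $\R$. So their $L^1$ distance is $2\int(\pi\varrho-\im G_{jj})_+\rd E$, and \eqref{lsc1} follows by bounded convergence. Finally, on the line $\im z=\eta_N$ the real part of $\av G-m$ is the conjugate function of its imaginary part. Kolmogorov's weak $L^1$ inequality and \eqref{lsc1} handle the second term in \eqref{lsc2}. \qed

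\medskip
We write $o_*(1)$ for a quantity depending on $N$ and $K$ that tends to zero when first $N\to\infty$ (in the sense of $\limsup$) and then $K\to\infty$. The sequence $\eta_N$ was arbitrary, so the left sides of \eqref{lsc1} and \eqref{lsc2} are $o_*(1)$ for $\eta=K/N$.

\begin{corollary}\label{cor:UI}
In the setting of Theorem \ref{thm:lsc},
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\ \E\int_\R\big(\im G_{\iota\iota}(E+\ii/N)-L\big)_+\rd E=0.
\]
\end{corollary}

\begin{proof}
Let $\nu$ be the spectral measure of $H$ at $e_\iota$. Partition $\R$ into intervals $J$ of length $\eta=K/N$, and call $J$ heavy if $\nu(J)>8\eta$. On a heavy interval, $\im G_{\iota\iota}(E+\ii\eta)\ge\nu(J)/(2\eta)>4$. Since $\pi\varrho\le1$, this gives
\[
\nu(J)\le4\int_J|\im G_{\iota\iota}(E+\ii\eta)-\pi\varrho(E)|\rd E.
\]
So the expected total mass of the heavy intervals is $o_*(1)$, and the same is true of their contribution to $\E\int\im G_{\iota\iota}(E+\ii/N)\rd E$. The other intervals contribute at most $CK$ to $\im G_{\iota\iota}(E+\ii/N)$, at every $E$.
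\end{proof}

\section{The Green's function at a fixed energy}\label{sec:fix}

In this section $E\in I$ is fixed and $1\le K\le2N$. We display the dependence on $K$ rather than on $z$. For $i\ne j$, let $\Gamma_{ij}(K)$ be the norm of the $2\times2$ submatrix of $G$ with indices $i,j$, maximized over all values of the entry $h_{ij}=\bar h_{ji}$ with the other entries kept fixed.

\begin{theorem}\label{thm:strong}
Let $X$ satisfy the assumptions of Theorem \ref{thm:fixed}. Let $H=X+Y$, where $Y$ is deterministic and has rank at most one. For all $\e,D>0$, uniformly in $E\in I$ and $1\le K\le 2N$,
\begin{equation}\label{strong}
\P(\|\Delta\|_2>\e)\le C_{\e,D}K^{-D},\qquad \E\,\Gamma_{ij}^D\le C_D.
\end{equation}
\end{theorem}

All probability bounds below are trivial for bounded $K$. So we may assume that $K$, and hence $N$, is large.

\begin{lemma}\label{lem:block}
There are $L\ge1$ and $\delta_0>0$ such that $\P(\Gamma_{ij}>L,\ \|\Delta\|_1\le\delta_0)\le C_DK^{-D}$ for all $D$.
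\end{lemma}

\begin{proof}
Let $M=\im G^{(ij)}$, where $G^{(ij)}$ is the resolvent of the minor without $i$ and $j$, extended by zero. By the Schur complement formula, $\Gamma_{ij}$ is at most the norm of the inverse of the Gram matrix of $M^{1/2}\bh_i$ and $M^{1/2}\bh_j$. The trace of this inverse is $\rho_i^{-2}+\rho_j^{-2}$, where $\rho_i$ is the distance from $M^{1/2}\bh_i$ to the line spanned by $M^{1/2}\bh_j$, and similarly for $\rho_j$.

Let $\Pi$ be the projection onto that line. Then $\rho_i^2=\bh_i^*M'\bh_i$ with $M'=M^{1/2}(1-\Pi)M^{1/2}$. The matrix $M'$ is independent of row $i$, and $0\le M'\le N/K$. By \eqref{minor} and $\tr(M-M')\le1/\eta$,
\[
\frac1N\sum_l|M'_{ll}-\im m|\le\|\Delta\|_1+\frac3K.
\]
We have $c\le\im m\le1$. So if $\|\Delta\|_1\le\delta_0$ with $\delta_0$ small, then $M'$ satisfies the hypothesis of Lemma \ref{lem:small}. That lemma bounds the probability that this hypothesis holds and $\rho_i^2\le c$ by $Ce^{-c\min(K,q^2)}$. This is at most $C_DK^{-D}$, because $K\le2N$ and $q^2/\log N\to\infty$.
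\end{proof}

Apply \eqref{herg} to the functions $v^*Gv$. Since the norm of a matrix is at most twice its numerical radius, $\Gamma_{ij}(K)\le2^{l+1}\Gamma_{ij}(2^lK)$. Thus $\Gamma_{ij}(K)>2^{l+1}L$ implies $\Gamma_{ij}(2^lK)>L$, which in turn forces $2^lK<N$. Summing over $l\ge0$, we get from Lemma \ref{lem:block} that
\begin{equation}\label{tail}
\E\big[\Gamma_{ij}(K)^r\,\one(\Gamma_{ij}(K)>2L)\,\one_\Omega\big]\le C_{r,D}K^{-D}
\end{equation}
for any $r,D$ and any event $\Omega$ on which $\|\Delta(K')\|_1\le\delta_0$ for all $K'\in[K,2N]$.

\begin{proof}[Proof of Theorem \ref{thm:strong}]
We first show that
\begin{equation}\label{l1}
\P(\|\Delta(K)\|_1>2\e)\le C_{\e,D}K^{-D}
\end{equation}
for small $\e\le\delta_0/2$. A rank one perturbation changes $\|\Delta\|_1$ by at most $1/K$, so we may take $Y=0$.

Let $K_n=2N(1+\e/4)^{-n}$. Let $\Omega_n$ be the event that $\|\Delta(K_l)\|_1\le\e$ for all $0\le l\le n$, with $\Omega_{-1}$ the whole space. For $n\ge1$, \eqref{herg} shows that on $\Omega_{n-1}$ we have $\|\Delta(K')\|_1\le2\e$ for all $K'\in[K_n,2N]$. It therefore suffices to prove $\P(\Omega_{n-1}\setminus\Omega_n)\le C_{\e,D}K_n^{-D}$ and to sum a geometric series.

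Set $K=K_n$, let $\e_1$ be a small multiple of $\e$, and put $\Theta=\frac1N\sum_j(|G_{jj}|-2L)_+$. By \eqref{tail},
\[
\P(\Theta>\e_1,\ \Omega_{n-1})\le C_{\e,D}K^{-D}.
\]
(For $n=0$ we simply have $\Theta=0$.) Let $\chi$ be a Lipschitz cutoff equal to one on $[0,1]$ and to zero on $[2,\infty)$, and define
\[
f_k=\chi(\Theta/\e_1)\,\frac{|d_k|}{1+|G_{kk}|}.
\]
The sums $(SG)_k$ are bounded on $\{\Theta\le2\e_1\}$. Hence $\av f$ is a Lipschitz function of $(G_{jj})$ in $\|\cdot\|_1$, with constant $C/\e_1$. If $f_k\ne0$, then the analogue of $\Theta$ for $G^{(k)}$ is at most $2\e_1+1/K$. So \eqref{defect} and Lemma \ref{lem:quad}(a) give $\E_kf_k\le C(\sqrt{\omega_k}+\e_1+K^{-1/2})$. By Lemma \ref{lem:conc}, $\P(\av f>C\e_1)\le e^{-c\e_1^2K}$.

Outside these two exceptional events, on $\Omega_{n-1}$, we have $\|d\|_1\le(1+2L)\av f+C\Theta\le C\e_1$. For $n=0$, \eqref{defect} gives $\|\Delta\|_1\le\frac43\|d\|_1\le\e$. For $n\ge1$, write \eqref{defect} as $(1-m^2S)\Delta=m\Delta\,(S\Delta)-md$. By \eqref{stab},
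\[
\|\Delta\|_1\le C\|\Delta\|_1^2+C\e_1\le4C\e^2+C\e_1\le\e.
\]
This proves \eqref{l1}.

Now let $Y$ be general. Lemma \ref{lem:block} and \eqref{l1} give $\P(\Gamma_{ij}(K)>L)\le C_DK^{-D}$. So the dyadic summation yields \eqref{tail} with $\Omega$ equal to the whole space. This proves the moment bound in \eqref{strong}. The first bound follows from \eqref{l1}, \eqref{tail} and
\[
\|\Delta\|_2^2\le(2L+1)\|\Delta\|_1+\frac4N\sum_j|G_{jj}|^2\one(|G_{jj}|>2L).\qedhere
\]
\end{proof}

\section{Quantum unique ergodicity}\label{sec:que}

We treat two settings together.
\begin{enumerate}
\item[(I)] $X$ satisfies \eqref{L} and $H$ is a small perturbation of $X$. The energy $E\in I$ is random and independent of $H$, and its density is bounded uniformly in $N$.
\item[(II)] $H=X$ satisfies the assumptions of Theorem \ref{thm:fixed}, and $E=E_N\in I$ is deterministic.
\end{enumerate}
By Theorems \ref{thm:lsc} and \ref{thm:strong}, in both settings and at $z=E+\ii K/N$,
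\begin{equation}\label{input}
\E\big[|\im G_{\iota\iota}-\im m|+|G_{\iota\iota}-m|\wedge1+|\av G-m|\wedge1\big]=o_*(1).
\end{equation}
Let $P_R$ be the spectral projection of $H$ onto $[E-R/N,E+R/N]$. In this section $A$ is a deterministic real diagonal matrix with $\tr A=0$ and $\|A\|\le1$, and all estimates are uniform in $A$.

\begin{proposition}\label{prop:que}
In both settings, $\E\|P_RAP_R\|_{\HS}^2\to0$ for every fixed $R$.
\end{proposition}

We study products of two resolvents, as in \cite{CES}. Let $G_2$ be either $G$ or $G^*$, and let $m_2$ be $m$ or $\bar m$ accordingly. Put
\[
T=\eta\,GAG_2,\qquad \bt=(T_{kk})_k.
\]
By the last identity in \eqref{schur}, $|u^*Tv|^2\le(u^*\im G\,u)(v^*\im G\,v)$. The next lemma is a soft form of the $T$-equation of \cite{EKYY2}.

\begin{lemma}\label{lem:T}
In both settings, $\E\|\bt\|_1=o_*(1)$.
\end{lemma}

\begin{proof}
Let $M=\eta G^{(k)}AG_2^{(k)}$. The formulas for a row and a column of the resolvent give
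\[
T_{kk}=G_{kk}(G_2)_{kk}\big(\eta A_{kk}+\bh_k^*M\bh_k\big).
\]
Take $k=\iota$. With probability $1-o(1)$ we have $\bh_k=\bx_k+\by_k$. In setting (I), integration over $E$ gives $\E\,\by_k^*(\im G^{(k)})\by_k\le C\av{Y^2}\to0$, and likewise $\E\,\bx_k^*(\im G^{(k)})\bx_k\le C$. The bound on $u^*Tv$ holds for $M$ with $G^{(k)}$ in place of $G$. So we may replace $\bh_k$ by $\bx_k$, with an error that vanishes in probability.

We have $|M_{jj}|\le\im G^{(k)}_{jj}$, $\|M\|_{\HS}^2\le N^2\av{\im G^{(k)}}/K$ and $\frac1N\sum_j|M_{jj}-T_{jj}|\le2/K$. Lemma \ref{lem:quad}(a) with $L=1$, together with \eqref{input}, gives $\E|\bx_k^*M\bx_k-(S\bt)_k|=o_*(1)$. Hence $T_{\iota\iota}-mm_2(S\bt)_\iota$ tends to zero in probability as $N\to\infty$ and then $K\to\infty$. Since $|T_{jj}|\le\im G_{jj}$, \eqref{input} upgrades this to
\[
\E\|(1-mm_2S)\bt\|_1=o_*(1).
\]
If $G_2=G$, the claim follows from \eqref{stab}. If $G_2=G^*$, then $\av\bt=\av{A\im G}$, which is $o_*(1)$ in $L^1$ because $\tr A=0$. We then apply \eqref{stab} to $\bt-\av\bt$.
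\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:que} in setting (I)]
Take $G_2=G^*$. Lemma \ref{lem:T} holds with $E$ uniform on any compact subinterval of $(-2,2)$. On the complement we use $|T_{jj}|\le\im G_{jj}$ and \eqref{lsc1}. Therefore $\E\int_\R|\av{AT}|\rd E=o_*(1)$. If $u_\alpha$ are the eigenvectors of $H$, a residue calculation gives
\[
\int_\R\av{AT}\rd E=\frac\pi N\sum_{\alpha,\gamma}|u_\alpha^*Au_\gamma|^2\frac{4\eta^2}{(\lambda_\alpha-\lambda_\gamma)^2+4\eta^2}.
\]
For $K\ge R$ this is at least $\frac\pi{4R}\int_\R\|P_RAP_R\|_{\HS}^2\rd E$. Let $N\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:que} in setting (II)]
Here $o(1)$ refers to $N\to\infty$ with $K$ fixed.

\emph{Step 1. Integration by parts.} Let $i\ne j$ and $\partial=\partial/\partial x_{ji}$, so that $\partial X=e_je_i^*+(2-\beta)e_ie_j^*$. Let $f$ be a smooth function of $X$. Suppose that its average over all other entries, viewed as a function of $x_{ij}$, has bounded first and second derivatives. Taylor expansion at $x_{ij}=0$ gives
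\begin{equation}\label{ibp}
|\E x_{ij}f-s_{ij}\E\,\partial f|\le C\,\E|x_{ij}|^2(|x_{ij}|\wedge1).
\end{equation}
We use this for $f=T_{ji}$ and for $f=G_{ji}W$, where $W=\overline{\av{v\Delta}}$ and $v$ is deterministic with $\|v\|_\infty\le1$.

The derivatives of these functions are polynomials in $W$ and in entries, with indices in $\{i,j\}$, of $G$, $T$ and $\eta G\operatorname{diag}(v)G$, and in their conjugates. Such entries are bounded by $\Gamma_{ij}$. Changing $x_{ij}$ changes $W$ by at most $2/K$. So \eqref{strong} verifies the hypothesis of \eqref{ibp}. The errors in \eqref{ibp}, summed over $i,j$ and divided by $N$, total $O(\av\omega)=o(1)$. The terms with $i=j$ contribute $O(N^{-1/2})$.

\emph{Step 2. One resolvent.} Let $\Lambda^2=\sup_v\E|\av{v\Delta}|^2$, the supremum being over $v$ as above. We claim that
\begin{equation}\label{Lam}
\Lambda\le C/K+o(1).
\end{equation}
We have $G-m=-m(X+m)G$. Test the diagonal of this identity against $b=(1-m^2S)^{-1}v$, which is bounded by \eqref{stab}, and multiply by $W$. Then \eqref{ibp} gives
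\[
\E|W|^2=m\,\E\av{b\,\Delta\,(S\Delta)}W+\frac mN\sum_{i,j}b_is_{ij}\,\E\big[(2-\beta)G_{ji}^2W-G_{ji}\,\partial W\big]+o(1).
\]
By \eqref{schur}, $N^{-2}\sum_{i,j}|G_{ji}|^2=\av{\im G}/K$ and $N^{-2}\sum_{i,j}|\partial W|^2\le C\av{\im G}/K^3$. So the sum over $i,j$ is at most $C\Lambda/K+C/K^2$.

Each $(S\Delta)_i$ is an average of $\Delta$ with weights bounded by $C_0$, so $\E\|S\Delta\|_2^2\le C_0^2\Lambda^2$. Splitting according to whether $\|\Delta\|_2\le\e$, we obtain from \eqref{strong}
\[
\E\|\Delta\|_2^2\|S\Delta\|_2^2\le C_0^2\e^2\Lambda^2+C_\e K^{-2}.
\]
Altogether $\Lambda^2\le C\e\Lambda^2+C_\e\Lambda/K+C/K^2+o(1)$. Taking $\e$ small proves \eqref{Lam}.

\emph{Step 3. Two resolvents.} Put $\Phi=\eta^2\,\E\tr(A\im G)^2$, and note that $\E\|T\|_{\HS}^2=\Phi/\eta^2$. By \eqref{stab} there is a bounded vector $b$ such that $(1-mm_2S)b$ is the diagonal of $A$. We test the identity $T=\eta mAG_2-m(X+m)T$ against $b$, and use
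\[
\partial T_{ji}=-G_{jj}T_{ii}-T_{jj}(G_2)_{ii}-(2-\beta)T_{ji}(G+G_2)_{ji}.
\]
With $\Delta_2$ denoting the diagonal of $G_2-m_2$, \eqref{ibp} gives
\[
\E\av{AT}=m\,\E\big[\av{b\,\bt\,(S\Delta)}+\av{\bt\,S(b\Delta_2)}\big]+O\big(N^{-2}\,\E\|G\|_{\HS}\|T\|_{\HS}\big)+o(1).
\]
Lemma \ref{lem:T} and \eqref{strong} imply $\E\|\bt\|_2^2=o_*(1)$. So the first term is $o_*(1)/K$, by \eqref{Lam}. The second term is at most $CK^{-3/2}\Phi^{1/2}$.

Now $\eta^2\tr GAG_2A=K\av{AT}$, and $2\tr(A\im G)^2=\re(\tr GAG^*A-\tr GAGA)$. Hence
\[
\Phi\le o_*(1)+C(\Phi/K)^{1/2},
\]
so $\Phi=o_*(1)$. For $K\ge R$ we have $\E\|P_RAP_R\|_{\HS}^2\le4\Phi$, which completes the proof.
\end{proof}

\section{Proof of the universality of local statistics}\label{sec:univ}

We extend Herglotz functions to the lower half plane by $u(\bar w)=\overline{u(w)}$. The following is the result from the literature on which our identification of the limit rests.

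\begin{theorem}[{Bourgade and Huang \cite[Theorem 1.5]{BH}}]\label{thm:BH}
Let $\beta\in\{1,2\}$. Let $\ms$ be a random Herglotz function whose representing measure is a locally finite sum of unit masses, repetitions being allowed. Assume that $\ms(w)$ has finite moments of all orders, and that for all $n\ge0$ and all nonreal $w,w_1,\dots,w_n$,
\[
\E\Big[\Big(1+\ms(w)^2+\big(\tfrac2\beta-1\big)\ms'(w)\Big)\prod_k\ms(w_k)+\frac2\beta\sum_k\partial_{w_k}\frac{\ms(w)-\ms(w_k)}{w-w_k}\prod_{l\ne k}\ms(w_l)\Big]=0.
\]
Then the poles of $\ms$ form the sine process with parameter $\beta$ and intensity $1/\pi$.
\end{theorem}

Let $A_k=\operatorname{diag}(Ns_{kj}-1)_j$. This matrix is traceless and has norm at most $C_0$. Let $Q_R$ be the spectral projection of $H^{(\iota)}$ onto $[E-R/N,E+R/N]$.

\begin{proposition}\label{prop:crit}
Let $X$ satisfy \eqref{L}. Let $H$ be as in the definition of a small perturbation, but with no assumption on $\tr Y^2$. Let $E\in I$ be independent of $H$. Assume that:
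\begin{enumerate}
\item[(U1)] $\E[|G_{\iota\iota}-m|\wedge1+|\av G-m|\wedge1]=o_*(1)$ at $z=E+\ii K/N$;
\item[(U2)] the variables $\im G_{\iota\iota}(E+\ii/N)$ are uniformly integrable;
\item[(U3)] $\|P_RA_\iota P_R\|_{\HS}\to0$ in probability, for every $R$;
\item[(U4)] $N|Q_R\by_\iota|^2\to0$ in probability, for every $R$.
\end{enumerate}
Then $\Xi_E$ converges in law to $\Sine$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, (a)$\Rightarrow$(c)]
Consider setting (I). Then (U1), (U2) and (U3) follow from \eqref{input}, Corollary \ref{cor:UI} and Proposition \ref{prop:que}. Integration over $E$ gives $N\,\E|Q_R\by_\iota|^2\le CR\av{Y^2}\to0$, which is (U4).

Suppose that the set of $E\in I$ with $\E F(\Xi_E)-\E F(\Sine)>\e$ had measure bounded below along a subsequence. Taking $E$ uniform on this set would contradict Proposition \ref{prop:crit}. The same applies to $-F$, and $I$ is arbitrary.
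\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Theorem \ref{thm:strong} gives (U1) and (U2), Proposition \ref{prop:que} gives (U3), and $Y=0$. So $\Xi_{E_N}$ converges in law. Moreover $\tr P_R\le2R\av{\im G(E_N+\ii R/N)}$ has bounded moments of all orders, by \eqref{strong}. Hence the sums over $k$-tuples are uniformly integrable, and their expectations converge.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
With $z=E+w/N$, define
\[
\ms_N(w)=\av G,\qquad \mg_N(w)=G_{\iota\iota},\qquad \mr_N(w)=\av{G^{(\iota)}},\qquad \mq_N(w)=-E-1/\mg_N(w).
\]
Let $E+\mu_\alpha/N$ and $v_\alpha$ be the eigenvalues and orthonormal eigenvectors of $H^{(\iota)}$, real if $\beta=1$. Put $\xi_\alpha=\sqrt N\,v_\alpha^*\bh_\iota$. By \eqref{schur} and Cramer's rule,
\begin{equation}\label{micro}
\mr_N=\sum_\alpha\frac1{\mu_\alpha-w},\qquad \mq_N=\frac wN-h_{\iota\iota}+\sum_\alpha\frac{|\xi_\alpha|^2}{\mu_\alpha-w},\qquad \ms_N=\mr_N+\frac{\mg_N'}{\mg_N}.
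\end{equation}
By (U1) and \eqref{minor}, all four functions, evaluated at $\ii K$, approach $m(E)$ in probability as $N\to\infty$ and then $K\to\infty$. Being Herglotz functions, they are therefore tight for locally uniform convergence, and their limits are Herglotz functions. Pass to a subsequence along which $(E,\ms_N,\mg_N)$ converges in law to $(E,\ms,\mg)$. The representing measures converge vaguely, so that of $\ms$ is a locally finite sum of unit masses.

\emph{Step 1. The overlaps $\xi_\alpha$ are asymptotically Gaussian.} Fix $R$ and write $Q=Q_R$. Both $\tr Q\le2R\im\mr_N(\ii R)$ and $\sum_{|\mu_\alpha|\le R}|\xi_\alpha|^2\le2R\im\mq_N(\ii R)$ are tight. We have $Hv_\alpha=(E+\mu_\alpha/N)v_\alpha+N^{-1/2}\bar\xi_\alpha e_\iota$. Expanding this in the eigenvectors of $H$ gives, for $R'\ge2R$,
\[
\|(1-P_{R'})Q\|_{\HS}^2\le\frac8{R'}\im\mg_N(\ii R')\sum_{|\mu_\alpha|\le R}|\xi_\alpha|^2.
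\]
This tends to zero in probability as $N\to\infty$ and then $R'\to\infty$. So (U3) implies $\|QA_\iota Q\|_{\HS}\to0$ in probability. Furthermore,
\[
Q_{jj}\le2(P_{R'})_{jj}+2|Q(1-P_{R'})e_j|^2,\qquad N(P_{R'})_{jj}\le C_{R'}\im G_{jj}(E+\ii/N).
\]
So (U2) implies that $\sum_jQ_{jj}\one(NQ_{jj}>L)\to0$ in probability as $N\to\infty$ and then $L\to\infty$.

By \eqref{pert} and (U4), we may replace $\xi_\alpha$, $|\mu_\alpha|\le R$, by $\sqrt N\,v_\alpha^*\bx_\iota$. Condition on $(E,\iota,H^{(\iota)})$. These variables are sums of independent centered terms, with covariance matrix $\delta_{\alpha\gamma}+v_\alpha^*A_\iota v_\gamma$. For $\beta=2$ their pseudo-covariances vanish. Their Lindeberg sum satisfies, for $L\ge1$,
\[
\sum_jNQ_{jj}\,\E\big[|x_{j\iota}|^2\big(\sqrt{NQ_{jj}}\,|x_{j\iota}|\wedge1\big)\big]\le L^{3/2}\omega_\iota+C_0\sum_jQ_{jj}\one(NQ_{jj}>L),
\]
where the expectation is conditional. By the central limit theorem, the conditional law of $(\xi_\alpha)_{|\mu_\alpha|\le R}$ approaches, in probability, that of independent standard Gaussians, real or complex according to $\beta$.

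\emph{Step 2. Replacement of one row.} Let $\hat H$ be obtained from $H$ by replacing row and column $\iota$ with those of an independent GOE or GUE matrix. Its variances are $1/N$ off the diagonal and $2/(\beta N)$ on it. We mark the quantities for $\hat H$ with hats. The $\hat\xi_\alpha$ are exactly independent standard Gaussians. So $\hat\mq_N(\ii K)-\mr_N(\ii K)$ has conditional second moment at most $2\im\mr_N(\ii K)/K+o(1)$. Thus $\hat\mq_N(\ii K)$ also approaches $m(E)$.

For fixed $w$ and $K$, and large $R$, \eqref{micro} gives
\[
\mq_N(w)=\mq_N(\ii K)+\sum_{|\mu_\alpha|\le R}|\xi_\alpha|^2\Big(\frac1{\mu_\alpha-w}-\frac1{\mu_\alpha-\ii K}\Big)+O_{w,K}\Big(\frac1N+\frac{\im\mq_N(\ii R)}R\Big).
\]
The same formula holds with hats. Let $N$, $R$ and $K$ tend to infinity in this order. By Step 1, $(E,\mr_N,\mq_N)$ and $(E,\mr_N,\hat\mq_N)$ have the same limits in law. By \eqref{micro}, $(E,\hat\ms_N,\hat\mg_N)$ also converges to $(E,\ms,\mg)$.

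Let $a=\min_I\im m$. We claim that, for all large $K$ and all $N$,
\begin{equation}\label{L2}
\E\big[|\hat\mg_N(\ii K)|^2\,\one(\im\hat\ms_N(\ii K)>a/2)\big]\le C.
\end{equation}
On this event, \eqref{minor} gives $\im\mr_N(\ii K)\ge a/4$. Moreover $1/|\hat\mg_N(\ii K)|\ge\sum_\alpha b_\alpha|\hat\xi_\alpha|^2$, where $b_\alpha=K/(\mu_\alpha^2+K^2)\le1/K$ and $\sum_\alpha b_\alpha=\im\mr_N(\ii K)$. When $\sum_\alpha b_\alpha\ge a/4$, the conditional Laplace transform of this quadratic form is at most $(1+2t/K)^{-aK/8}$. Integrating against $t\rd t$ proves \eqref{L2}.

\emph{Step 3. The conditional mean of $\mg$.} Averaging over $\iota$ gives $\E[\mg_N\,|\,E,H]=\ms_N$. By \eqref{herg} and (U2), the differences $\mg_N(w)-\mg_N(\ii K)$ are uniformly integrable. Hence
\[
\E[\mg(w)-\mg(\ii K)\,|\,E,\ms]=\ms(w)-\ms(\ii K).
\]
Let $\Omega_K=\{\im\ms(\ii K)>a/2\}$, so that $\P(\Omega_K)\to1$. By \eqref{L2} and Fatou's lemma, $\mg(\ii K)\one_{\Omega_K}$ is bounded in $L^2$. Therefore $\mg(w)$ is integrable on $\Omega_K$, and on this event
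\[
\E[\mg(w)\,|\,E,\ms]-\ms(w)=\E[\mg(\ii K)\,|\,E,\ms]-\ms(\ii K).
\]
As $K\to\infty$, both $\mg(\ii K)$ and $\ms(\ii K)$ tend to $m(E)$ in probability. By the $L^2$ bound, the right side tends to zero in probability. The left side does not depend on $K$. We conclude that
\begin{equation}\label{condmean}
\E[\mg(w)\,|\,E,\ms]=\ms(w).
\end{equation}

\emph{Step 4. The loop equations.} Let $F$ be a smooth compactly supported function of $E$ and of finitely many values $\ms(w_k)$. We take the list of points $w_k$ to be closed under conjugation, and write $\partial_kF$ for the Wirtinger derivative in $\ms(w_k)$. Define
\[
\mathcal L(\mg,\ms;F)=\Big(1+E\mg(w)+\mg(w)\ms(w)+\big(\tfrac2\beta-1\big)\mg'(w)\Big)F+\frac2\beta\sum_k\partial_kF\;\partial_{w_k}\frac{\mg(w)-\mg(w_k)}{w-w_k}.
\]
Start from $1+z\hat G_{\iota\iota}=\sum_j\hat h_{\iota j}\hat G_{j\iota}$, multiply by $F$ evaluated at $(E,\hat\ms_N)$, and integrate by parts in the Gaussian row. With $z_k=E+w_k/N$ we have
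\[
\frac1N(\hat G^2)_{\iota\iota}=\hat\mg_N'(w),\qquad \frac1{N^2}\big(\hat G(z_k)^2\hat G(z)\big)_{\iota\iota}=\partial_{w_k}\frac{\hat\mg_N(w)-\hat\mg_N(w_k)}{w-w_k}.
\]
We obtain the exact identity $\E\,\mathcal L(\hat\mg_N,\hat\ms_N;F)=-\frac wN\E[\hat\mg_N(w)F]$.

Apply this with $F\chi(\ms(\ii K))$ in place of $F$. Here $\chi$ is smooth, has compact support in $\{\im>a/2\}$, and equals one near $m(I)$. By \eqref{herg} and \eqref{L2}, all terms are bounded in $L^2$, so we may let $N\to\infty$. Since $\mathcal L$ is affine in $\mg$, \eqref{condmean} and Cauchy's formula allow us to replace $\mg$ by $\ms$.

Now let $K\to\infty$. On the support of $F$, the function $\ms$ is locally bounded, by \eqref{herg}. The terms containing a derivative of $\chi$ carry the factor
\[
\frac{\ms(w)-\ms(w')}{(w-w')^2}-\frac{\ms'(w')}{w-w'}=O(K^{-2}),\qquad w'=\pm\ii K.
\]
Dominated convergence gives
\begin{equation}\label{loop}
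\E\,\mathcal L(\ms,\ms;F)=0.
\end{equation}

To obtain moments, write $\ms=\ms(w)$, and let $\psi=\psi_0(|\ms|/L)$ for a smooth cutoff $\psi_0$ equal to one near zero. Take $F=\bar\ms^2|\ms|^{2n-4}\psi^{2n}$ with $n\ge2$. By \eqref{herg}, the derivatives and difference quotients of $\ms$ in \eqref{loop} are at most $C|\ms|$. So \eqref{loop} gives $\E(|\ms|\psi)^{2n}\le C\,\E(1+|\ms|\psi)^{2n-1}$, uniformly in $L$. Hence all moments of $\ms(w)$ are finite, and \eqref{loop} extends to polynomials $F$.

Since $F$ may contain an arbitrary smooth factor depending on $E$, these identities hold conditionally on $E$. This is true first for a countable dense set of points $w,w_k$, and then for all points by continuity. Put $\rho=\pi\varrho(E)$ and $\tilde\ms(w)=(\ms(w/\rho)+E/2)/\rho$. Because $1+E\ms+\ms^2=\rho^2+(\ms+E/2)^2$, the function $\tilde\ms$ satisfies the hypotheses of Theorem \ref{thm:BH}, conditionally on $E$. Its poles, divided by $\pi$, form the limit of $\Xi_E$. So every subsequential limit of $\Xi_E$ is $\Sine$.
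\end{proof}

\section{Proofs of the remaining statements}\label{sec:rest}

\subsection{Necessity of the Lindeberg condition}

\emph{(c)$\Rightarrow$(b).} Each eigenvalue contributes at most $(1+o(1))/N$ to $\int_I\varrho(E)\,\Xi_E([0,1])\rd E$, and it contributes only if it lies within $C/N$ of $I$. Apply (c) to bounded continuous minorants of $\Xi\mapsto\Xi([0,1])$. It follows that the expected fraction of eigenvalues in any neighborhood of $I$ is at least $\int_I\varrho-o(1)$. As $\varrho$ has total mass one, (b) follows.

\medskip
\emph{(b)$\Rightarrow$(a).} We have $\E\av{X^2}=1=\int x^2\varrho(x)\rd x$. So (b) implies $\E\av{(X^2-4)_+}\to0$. Let $R_i=\sum_j|x_{ij}|^2=(X^2)_{ii}$. By Jensen's inequality, $\E(R_\iota-4)_+\to0$.

Fix $\e>0$ and let $n_i$ be the number of $j$ with $|x_{ij}|>\e$. It is a sum of independent Bernoulli variables with parameters at most $C_0/(N\e^2)$, and its mean $\nu_i$ is at most $\e^{-2}$. So its law is within $o(1)$ of the Poisson law with mean $\nu_i$ in total variation. Since $\P(n_\iota\ge5\e^{-2})\le\P(R_\iota\ge5)\to0$, we must have $\av\nu\to0$. Finally,
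\[
\sum_j|x_{ij}|^2\one(|x_{ij}|>\e)\le8n_i+2(R_i-4)_+,
\]
which gives \eqref{L}. The proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Proof of Corollary \ref{cor:ER}}

Let $q^2=(N-1)p(1-p)$, $X=H-\E H$ and $Y=\E H$. Then $s_{ij}=(1-\delta_{ij})/(N-1)$, and $|x_{ij}|,|\tilde x_{ij}|\le1/q$. So \eqref{L} and \eqref{F} hold. Also $\tr Y^2=Np/(1-p)$. If $p\to0$, the first claim therefore follows from Theorem \ref{thm:main}. By passing to subsequences, it remains to prove the second claim.

Let $\be=N^{-1/2}(1,\dots,1)$ and $\theta=Np/q$. Then $H=X+\theta\be\be^*-p/q$. The last term only shifts the energy by $o(1)$, so we drop it and take $Y=\theta\be\be^*$. Theorem \ref{thm:strong} gives (U1), (U2) and the moment bounds on $\tr P_R$. Since $A_k=(1-Ne_ke_k^*)/(N-1)$, condition (U3) follows from (U2).

To check (U4), fix $\eta_0>0$ and let $z=E+\ii\eta_0$ and $k=\iota$. Let $\mathcal G=(X-z)^{-1}$ and $u=\be^*\mathcal G^{(k)}\be$. The rank one formula gives $\be^*G^{(k)}\be=u/(1+\theta u)$. Hence, for $R/N\le\eta_0$,
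\[
N|Q_R\by_k|^2=\theta^2|Q_R\be|^2\le2\eta_0\,\theta^2\im\frac u{1+\theta u}\le\frac{2\eta_0}{\im u}.
\]
As $\eta_0$ is arbitrary, it suffices to show that $u-m(z)\to0$ in probability.

Put $\zeta_k=\bx_k^*\mathcal G^{(k)}\be$. With constants depending on $\eta_0$,
\[
\E\zeta_k=0,\qquad \E|\zeta_k|^2\le C/N,\qquad \E|\zeta_k|^4\le C(N^{-2}+q^{-2}N^{-1}).
\]
We also have
\[
(\mathcal G\be)_k=\mathcal G_{kk}(N^{-1/2}-\zeta_k),\qquad \be^*\mathcal G\be-\be^*\mathcal G^{(k)}\be=\mathcal G_{kk}(N^{-1/2}-\zeta_k)^2.
\]
The first identity and Lemma \ref{lem:global} give
\[
\E\,\be^*\mathcal G\be=\E\av{\mathcal G}-N^{-1/2}\sum_k\E(\mathcal G_{kk}-m)\zeta_k=m+o(1).
\]
The second identity shows that $u-\be^*\mathcal G\be\to0$ in probability. By the Efron--Stein inequality over rows, it also shows that $\operatorname{Var}(\be^*\mathcal G\be)\le C(N^{-1}+q^{-2})$. This proves (U4), and Proposition \ref{prop:crit} applies. \qed

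\subsection{Proof of Proposition \ref{prop:sharp}}

Since $\sum_NN^{-1/2}=\infty$, there are intervals $J_N\subset[0,2]$ of length $N^{-1/2}$ that cover each point of $[0,2]$ infinitely often. Let $d=\frac1{20}\log N$. For large $N$, let the entries have the following symmetric law:
\begin{itemize}
\item $|x|=(4C_1\log N)^{-1/2}$ with probability $d/N$;
\item $|x|=b$ with probability $d/N$;
\item $|x|$ is uniform on $J_N$ with probability $1/(N\log N)$;
\item $x=0$ otherwise.
\end{itemize}
Here $b=O((\log N)^{-1/2})$ is chosen so that $\E x^2=1/N$. Then \eqref{L} holds. The first value gives \eqref{F} with $q^2=C_1\log N$.

Suppose that $|E|\in J_N$. Call a pair $i<j$ resonant if $\big||x_{ij}|-|E|\big|\le1/N$ and all other entries of rows $i$ and $j$ vanish. Each resonant pair produces an eigenvalue within $1/N$ of $E$. A given pair is resonant with probability $N^{-3/2-1/5+o(1)}$, so the expected number of resonant pairs is $N^{3/10+o(1)}$. Overlapping pairs exclude each other. For disjoint pairs, the joint probability is $1+o(1)$ times the product. By Chebyshev's inequality, the number of resonant pairs tends to infinity in probability along those $N$ with $|E|\in J_N$. \qed

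\appendix
\section{Large deviation estimates}

In the first two lemmas, $M$ is a deterministic matrix whose $k$-th row and column vanish. We write $x_j=x_{jk}$ and $s_j=s_{jk}$.

\begin{lemma}\label{lem:quad}
Let $L,K\ge1$.
\begin{enumerate}
\item[(a)] We have
\[
\E\Big|\bx_k^*M\bx_k-\sum_js_jM_{jj}\Big|\le C\Big(L\sqrt{\omega_k}+\frac1N\sum_j(|M_{jj}|-L)_++\frac{\|M\|_{\HS}}N\Big).
\]
\item[(b)] If $0\le M\le N/K$ and $t=\sum_js_jM_{jj}\one(M_{jj}\le L)$, then
\[
\E(t-\bh_k^*M\bh_k)_+\le CL(\sqrt{\omega_k}+\omega_k'+K^{-1/2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The off-diagonal part has second moment at most $2C_0^2\|M\|_{\HS}^2/N^2$. Write $M_{jj}=b_j+b_j'$ with $|b_j|\le L$ and $|b_j'|=(|M_{jj}|-L)_+$. The $b_j'$ contribute at most $2\sum_js_j|b_j'|$. In $\sum_jb_j(|x_j|^2-s_j)$, split $|x_j|^2$ according to whether $|x_j|\le1$, and center both parts. The first part has variance at most $L^2\omega_k$. The second has $L^1$ norm at most $2L\omega_k$, and $\omega_k\le1$.

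(b) Since $t\le L$, we may replace $\bh_k$ by $\bx_k+\by_k$ at the cost $L\omega_k'$. Let $J=\{j:M_{jj}\le L\}$, and let $\bx_J$ be the restriction of $\bx_k$ to $J$. Let $\Pi$ be the projection onto the span of $M^{1/2}(\bx_k-\bx_J+\by_k)$. It is independent of $\bx_J$, and
\[
|M^{1/2}(\bx_k+\by_k)|^2\ge|(1-\Pi)M^{1/2}\bx_J|^2=\bx_J^*M\bx_J-|\Pi M^{1/2}\bx_J|^2.
\]
The last term has expectation at most $C_0\|M\|/N\le C_0/K$. Now apply (a) to the restriction of $M$ to $J$. Its squared Hilbert--Schmidt norm is at most $\sum_{j\in J}(M^2)_{jj}\le N^2L/K$.
\end{proof}

The next proof follows the Fourier approach to concentration functions of Esseen \cite{Es}.

\begin{lemma}\label{lem:small}
Assume \eqref{F}, and let $\bh=\bx_k+\by$ with $\by$ an arbitrary deterministic vector. Suppose that $0\le M\le N/K$ and $\sum_js_j\one(a\le M_{jj}\le2)\ge1/2$ for some $a>0$. Then
\[
\P(\bh^*M\bh\le c)\le Ce^{-c\min(K,q^2)},
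\]
with $c,C>0$ depending only on $a,c_0,C_0$.
\end{lemma}

\begin{proof}
We may assume that $K$ is large. Let $\zeta$ be a standard complex Gaussian vector, $\gamma=M^{1/2}\zeta$ and $t=\min(K,q^2)$. Then $e^{-t\bh^*M\bh}=\E_\zeta\exp(2\ii\sqrt t\,\re\gamma^*\bh)$. For $v\in\mathbb C$ define
\[
\psi_j(v)=(1-|v|)_+\Big(\E\,(\re\bar v\tilde x_j)^2\one(|\tilde x_j|\le1/q)\Big)^{1/2}.
\]
Since $1-\cos y\ge y^2/4$ for $|y|\le2$,
\[
\big|\E\exp(2\ii\sqrt t\,\re\bar vx_j)\big|^2=\E\cos(2\sqrt t\,\re\bar v\tilde x_j)\le1-t\psi_j(v)^2.
\]
Hence $\E e^{-t\bh^*M\bh}\le\E_\zeta e^{-t\Psi^2/2}$, where $\Psi^2=\sum_{j\ne k}\psi_j(\gamma_j)^2$.

Each $\psi_j$ is Lipschitz with constant $\sqrt{2s_j}$. So $\Psi$ is a Lipschitz function of $\zeta$ with constant $\sqrt{2C_0/K}$. Each $\gamma_j$ is a rotation invariant Gaussian of variance $M_{jj}$, so \eqref{F} gives $\E\Psi^2\ge c$. By Gaussian concentration, $\P(\Psi\le c')\le e^{-c'K}$ for some $c'>0$. Thus $\E e^{-t\bh^*M\bh}\le2e^{-c''t}$, and Markov's inequality completes the proof.
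\end{proof}

The last lemma is a variant of Chatterjee's argument \cite{Ch}.

\begin{lemma}\label{lem:conc}
Let $f_k\ge0$ be bounded functions of $H$, with $\E_kf_k\le a_k$ for deterministic numbers $a_k$. Suppose that, for each $k$, the average $F=\av f$ is within $\kappa$ of a function $F^{(k)}$ of $H^{(k)}$. Then
\[
\P(F\ge e^2\av a+t)\le e^{-t/\kappa}\qquad(t>0).
\]
\end{lemma}

\begin{proof}
For $0\le\lambda\le1/\kappa$,
\[
\frac{\mathrm d}{\mathrm d\lambda}\E e^{\lambda F}\le\frac eN\sum_k\E f_ke^{\lambda F^{(k)}}\le\frac eN\sum_ka_k\,\E e^{\lambda F^{(k)}}\le e^2\av a\,\E e^{\lambda F}.
\]
So $\log\E e^{F/\kappa}\le e^2\av a/\kappa$. Now use Markov's inequality.
\end{proof}

\end{document}
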